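# Parameter counting is asymptotically exact for factorizations into two-qubit gates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-qubit unitary is exactly a product of one-qubit gates and $(\frac14+o(1))4^n$ CNOT gates, with no ancillas. This matches the 2004 lower bound of Shende, Markov and Bullock. The best previous constant was $85/192$. We also determine the optimal leading constant, for both size and depth, for every entangling two-qubit gate and for states and isometries as well as unitaries. For CNOT gates and for unrestricted two-qubit gates, the ordinary one-dimensional brick wall attains the optimum. As a consequence, we find the asymptotic exact complexity of random brick-wall circuits.

## 1. Introduction

Edelman and Jeong [1] derive 53 matrix factorizations from Cartan decompositions, and point to quantum computing as a field that uses them. There, such factorizations are applied recursively to write a unitary matrix as a product of two-qubit gates [2]. The basic question is whether the number of factors can be brought down to the number suggested by counting parameters. We show that, asymptotically, it can.

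### Setting

Let $N=2^n$. A *gate model* specifies the native two-qubit gates. These are either one fixed entangling gate $G\in U(4)$, or all of $U(4)$ (the *unrestricted model*). Entangling means not of the form $a\otimes b$ or $\mathrm{SWAP}\cdot(a\otimes b)$.

A *layout* is a sequence of layers of disjoint ordered pairs of qubits. Its *size* is the number of pairs and its *depth* is the number of layers. A circuit with this layout has a native gate on each pair, and arbitrary one-qubit gates before, between and after the layers. The *brick wall* alternates the layers $(1,2),(3,4),\dots$ and $(2,3),(4,5),\dots$.

For $1\le m\le N$, the $N\times m$ matrices with orthonormal columns form a manifold of dimension
$$d=2Nm-m^2 .$$
A layout is *$m$-universal* if each such matrix consists of the first $m$ columns of some circuit with that layout. The case $m=N$ is unitary synthesis, and $m=1$ is state preparation.

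Let $\mathfrak l\subset\mathfrak{su}(4)$ be the Lie algebra of $SU(2)\otimes SU(2)$. Put
$$\kappa=\dim(\mathfrak l+G^{-1}\mathfrak lG)-6,$$
and put $\kappa=9$ in the unrestricted model. Section 2.1 computes $\kappa$ from the ODO factorization of [1]:

| native gate | $\sqrt{\rm SWAP}$ | CNOT, CZ, iSWAP | $\sqrt{\rm iSWAP}$ | generic $G$ | unrestricted |
|---|---|---|---|---|---|
| $\kappa$ | 3 | 4 | 5 | 6 | 9 |

Counting parameters shows that almost every target needs at least
$$(d-3n-1)/\kappa \tag{1}$$
native gates, even if the layout may depend on the target.

### Previous results

For unitaries, the count (1) appears in Barenco et al. [3] for $\kappa=9$ and in Shende, Markov and Bullock [4] for CNOT. The known CNOT upper bounds $(c+o(1))4^n$ are as follows.

| method | $c$ |
|---|---|
| cosine–sine decomposition (2004) [5] | $1$ |
| quantum Shannon decomposition (2006) [6] | $23/48\approx0.479$ |
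| block-ZXZ decomposition (2024) [7] | $22/48\approx0.458$ |
| Kang and Oh (November 2026) [8] | $85/192\approx0.443$ |

For $\sqrt{\rm iSWAP}$, the constant $139/192$ is proved in [9]. For states, the CNOT bound $\frac{23}{24}2^n$ of [10] was lowered to $\frac{11}{12}2^n$ in [11] and reduced further in [8], against a lower bound of about $\frac12 2^n$. Depth $O(4^n/n)$ was known, including on a line [12, 13].

Wierichs, Kottmann and Killoran [14] conjectured that the CZ brick wall is universal as soon as it has enough parameters. They gave numerical evidence for $n\le5$.

### New results

Implied constants depend only on the gate model. In particular, they do not depend on $m$.

**Theorem 1.** For all $n$ and $1\le m\le 2^n$, there is an $m$-universal CNOT layout of size
$$\big(1+O(2^{-n/500})\big)\,\frac d4 .$$
Thus the worst-case CNOT complexity is $(\frac14+o(1))4^n$ for unitaries and $(\frac12+o(1))2^n$ for states.

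**Theorem 2.** In every gate model, the least size and the least depth of an $m$-universal layout are
$$\big(1+O(n^{-1/3})\big)\frac d\kappa\qquad\text{and}\qquad\big(1+O(n^{-1/3})\big)\frac{2d}{\kappa n}.$$
A single layout satisfies both estimates.

**Theorem 3.** For CZ (equivalently CNOT) and in the unrestricted model, the layout in Theorem 2 can be taken to be the brick wall.

Let $\mathcal C(U)$ be the least number of unrestricted two-qubit gates, on any pairs, whose product is $U$.

**Corollary 4.** Let $U$ be a brick-wall circuit of even depth with $r$ independent Haar-random gates. Almost surely,
$$\mathcal C(U)=\big(1+O(n^{-1/3})\big)\min\{r,\;4^n/9\}+O(n).$$

This gives the sharp slope and the sharp saturation point in the Brown–Susskind conjecture for exact complexity. Haferkamp et al. [15] proved the lower bound $r/(9n(n-1))-n/3$ before saturation. Nearly linear lower bounds for approximate complexity, which we do not treat, are in [16].

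Our results are asymptotic, and the circuits are not competitive for small $n$. We do not decide whether exactly $\lceil(4^n-3n-1)/4\rceil$ CNOT gates always suffice.

### Method

We start from a *tile*, a relatively short circuit whose parameters move it in independent directions (Section 6). Conjugates of one tile can be packed, with almost no waste, to cover a neighbourhood of the identity in a group of block-diagonal matrices (Sections 3 and 4). A pivoted elimination based on the polar decomposition then reduces every target to such near-identity matrices, again with almost no waste (Section 5).

## 2. Preliminaries

Logarithms of numbers are to base 2. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\Pi_{\mathcal V}$ for the orthogonal projection onto $\mathcal V$.

### 2.1 The number $\kappa$ and the lower bound

In the magic basis, $SU(2)\otimes SU(2)$ is $SO(4)$, and the non-entangling gates are the scalar multiples of $O(4)$. The ODO factorization ($\mathcal F_1$ in [1]) gives $G=O_1\operatorname{diag}(\delta_1,\dots,\delta_4)O_2$ with $O_1,O_2\in O(4)$.

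Conjugation by the diagonal factor multiplies the $(a,b)$ entry of $X\in\mathfrak{so}(4)$ by $\delta_a/\delta_b$. The result is real exactly when $X_{ab}=0$ for all $a,b$ with $\delta_a^2\ne\delta_b^2$. Hence
$$\kappa=\#\{a<b:\delta_a^2\neq\delta_b^2\}\in\{3,4,5,6\}.$$

Consider the map from the parameters of a layout of size $\ell$ to $U(N)$. Its differential has rank at most
$$\kappa\ell+3n+1. \tag{2}$$
Indeed, the initial one-qubit gates and the phase contribute $3n+1$ directions. The directions contributed by a native gate and the two one-qubit gates after it, moved to just before that gate, lie in $G^{-1}\mathfrak lG$ (or in $\mathfrak{su}(4)$ in the unrestricted model). The directions in $\mathfrak l$ have already been counted, so at most $\kappa$ are new.

Sard's theorem now gives (1). Since a layer has at most $n/2$ gates, this proves the lower bounds in Theorems 1–3. For the upper bounds we may assume that $n$ is large.

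### 2.2 Cheap operations

An operation is *cheap* if it is a product of at most $n^c$ two-qubit gates, where $c$ is a sufficiently large absolute constant. A one-qubit gate conditioned on prescribed values of other qubits needs $O(n^2)$ two-qubit gates and no ancillas [3]. A Clifford unitary on $k$ qubits needs $O(k^2)$ gates. Consequently the following are cheap, also when conditioned on prescribed values of other qubits:

- phases, and two-level unitaries on any set of qubits;
- Clifford unitaries, including swaps of registers;
- Pauli rotations.

By Givens elimination, a conditioned unitary on at most $k+1$ qubits is a product of $O(4^k)$ cheap operations.

*In each model, one fixed layout of size $n^{O(1)}$ realizes every cheap operation.* For a fixed $G$, the gate $G$ and the one-qubit gates generate $U(4)$ exactly [17]. By Baire's theorem, the circuits of some two-qubit layout contain a ball in $U(4)$ for the bi-invariant Riemannian metric. A fixed power of this layout therefore realizes all of $U(4)$. Place that power on every pair in turn, and repeat $n^c$ times.

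*For CZ and in the unrestricted model, this layout can be a brick wall of even depth.* In the unrestricted model, use swaps. For CZ, let $B_o,B_e$ be the two layers, which are commuting involutions. Inserting a product $u$ of one-qubit gates into four consecutive layers gives
$$B_eB_oB_e\,u\,B_o=B_ouB_o\qquad\text{or}\qquad B_e\,u\,B_oB_eB_o=B_euB_e .$$
Choose any set of edges of one parity, and take $u=e^{i\pi X/4}$ at one endpoint of each. The result is $e^{i\pi X\otimes Z/4}$ on the chosen edges and the identity elsewhere. This gate equals CZ up to one-qubit gates. Three CZ gates suffice for any two-qubit gate [4]. Thus:

(∗) *The CZ brick wall simulates the unrestricted brick wall with a constant factor loss in depth.*

### 2.3 Tiles

Let $K=2^k$ and $\mathfrak g=\mathfrak{su}(K)$, with inner product $\langle A,B\rangle=\operatorname{tr}(A^*B)/K$. The matrices $iP$, for non-identity Pauli strings $P$, form an orthonormal basis.

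Fix a $k$-qubit circuit $C_0$ of size $\ell$. A *mark* is a position in the circuit together with a Pauli string $P\ne I$, such that $e^{i\theta P}$ can be inserted there without changing the layout. We allow at most $15\ell$ marks.

To *transport* an operator from one time to another is to conjugate it by the intervening part of $C_0$. Transporting each $iP$ to the output, the circuit with rotations inserted becomes
$$C(\theta)=\Big(\prod_s e^{\theta_sA_s}\Big)C_0,\qquad A_s\in\mathfrak g,\quad\|A_s\|=1.$$
Its *frame operator* is $\mathcal F=\sum_s\langle A_s,\cdot\rangle A_s$. Transport is isometric, so the spectrum of $\mathcal F$ may be computed at any common time.

The marked circuit is a *tile of rank $\nu$* if $\mathcal F\succeq K^{-1}\Pi_{\mathcal V}$ for some $\nu$-dimensional subspace $\mathcal V\subset\mathfrak g$.

Let $R_i$ denote the register of qubits $(i-1)k+1,\dots,ik$, where qubit 1 is the least significant.

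**Proposition 5.** Let $k$ be sufficiently large, $t\ge8$ a power of two, and $q\ge1$ an integer, with
$$n\ge26k,\qquad t^{16}\le K,\qquad qk+17\log t\le n.$$
Suppose there is a $k$-qubit tile of size $\ell$, depth $h$ and rank $\nu\ge\max\{\ell,h,t^9\}$. Then for every $m$ there is an $m$-universal layout with
$$\text{size}\le d\Big(\frac\ell\nu+\frac{n^{O(1)}}t\Big),\qquad \text{depth}\le d\Big(\frac h{q\nu}+\frac{n^{O(1)}}t\Big).$$
It is a concatenation of layouts for cheap operations and of *tile rounds*. In a tile round, copies of the tile run simultaneously on some of $R_1,\dots,R_q$.

Sections 3–5 prove this proposition.

## 3. Packing conjugates of a tile

Put
$$M=t^8\le K^{1/2},\qquad\mathfrak h=\mathfrak g^M,\qquad D=\dim\mathfrak h=M(K^2-1),\qquad L=\lfloor D/\nu\rfloor.$$
Give $\mathfrak h$ the direct-sum inner product, with norm $|\cdot|$. For a tuple $c=(c_x)_{x=1}^M$ of unitaries, define the isometry
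$$E_c:\mathcal V\to\mathfrak h,\qquad E_cA=M^{-1/2}(c_xAc_x^{-1})_x.$$
For an operator $B$ on $\mathfrak g$ or $\mathfrak h$, let $\tau(B)$ be its trace divided by the dimension.

**Lemma 6.** Let $c_x=c'_xg_x$, where the $c'_x$ are fixed unitaries and the $g_x$ are independent uniformly random Clifford unitaries. For every symmetric operator $B$ on $\mathfrak h$,
$$\mathbb E\,\|E_c^*BE_c-\tau(B)I\|_F^2\le3\nu\|B\|^2/M.$$

*Proof.* Let $O_x$ be conjugation by $c_x$ on $\mathfrak g$. The Clifford group contains the Pauli group and permutes the non-identity Pauli strings transitively up to sign. Hence, for every operator $X$ on $\mathfrak g$,
$$\mathbb EO_x=0,\qquad \mathbb E\,O_xXO_x^*=\mathbb E\,O_x^*XO_x=\tau(X)I.$$
Write $E_c^*BE_c=M^{-1}\sum_{x,y}Y_{xy}$, where $Y_{xy}$ is the compression of $O_x^*B_{xy}O_y$ to $\mathcal V$. The mean of $E_c^*BE_c$ is $\tau(B)I$.

By independence and $\mathbb EO_x=0$, the random matrices $Y_{xx}-\mathbb EY_{xx}$ and $Y_{xy}+Y_{yx}$ for $x<y$ are mutually orthogonal in $L^2$. Each diagonal term has variance at most $\nu\|B\|^2$. For $x\ne y$,
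$$\mathbb E\|Y_{xy}\|_F^2=\Big(\frac{\nu}{K^2-1}\Big)^2\|B_{xy}\|_F^2.$$
So the off-diagonal terms contribute at most $2\big(\frac{\nu}{K^2-1}\big)^2D\|B\|^2\le2M\nu\|B\|^2$. Add the contributions and divide by $M^2$. ∎

The next lemma adapts the moving-barrier method of Batson, Spielman and Srivastava [18].

**Lemma 7.** There are Clifford unitaries $g_{i,x}$, for $1\le i\le L$ and $1\le x\le M$, with the following property. If $c_{i,x}=g_{1,x}C_0g_{2,x}C_0\cdots C_0g_{i,x}$, then
$$S=\sum_{i=1}^LE_{c_i}E_{c_i}^*$$
has at most $9D/t$ eigenvalues below $t^{-2}$.

*Proof.* Put
$$\Delta=\frac\nu D\Big(\frac1t-\frac7{t^2}\Big)\le t^{-9},\qquad\lambda_i=\frac1t-i\Delta.$$
Then $7t^{-2}\le\lambda_L\le8t^{-2}$. Let $S_i$ be the $i$-th partial sum. We choose the Clifford unitaries successively so that
$$\operatorname{tr}(S_i+\lambda_i)^{-1}\le tD. \tag{3}$$
This holds for $i=0$.

Assume (3) for some $i<L$. Set $B=(S_i+\lambda_{i+1})^{-1}$, $a=\tau(B)$ and $b=\tau(B^2)$. We have $\|B\|\le t^2$ and $B-(S_i+\lambda_i)^{-1}\preceq\Delta B^2$. Therefore
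$$a\le t+\Delta b\le t+1.$$
If $a\le t$, every choice works. Otherwise $b\ge a^2>t^2$.

Apply Lemma 6 to $t^{-2}B$ and $t^{-4}B^2$, and add the two estimates. Since $\sqrt{6/M}\le\frac52t^{-4}$, we can choose $E=E_{c_{i+1}}$ so that $X=E^*BE$ and $Y=E^*B^2E$ satisfy
$$\|X-aI\|_F\le\tfrac52\sqrt\nu\,t^{-2},\qquad\|Y-bI\|_F\le\tfrac52\sqrt\nu\le\tfrac52\sqrt\nu\,bt^{-2}.$$
As $X\succeq0$, it follows that
$$\begin{aligned}\operatorname{tr}\big[(I+X)^{-1}Y\big]&\ge\frac{\nu b}{1+a}-b\sqrt\nu\,\|X-aI\|_F-\sqrt\nu\,\|Y-bI\|_F\\&\ge\nu b\Big(\frac1{t+2}-\frac5{t^2}\Big)\ge D\Delta b.\end{aligned}$$
The Woodbury identity now gives
$$\operatorname{tr}(S_{i+1}+\lambda_{i+1})^{-1}=Da-\operatorname{tr}\big[(I+X)^{-1}Y\big]\le tD.$$
This proves (3). For $i=L$, each eigenvalue of $S$ below $t^{-2}$ contributes at least $t^2/9$ to the left side of (3). ∎

We supply the missing directions one at a time. Let $\mathcal Z$ be the span of the eigenvectors of $S$ with eigenvalue below $t^{-2}$. Write a basis of $\mathcal Z$ as the columns of a matrix, in the Pauli coordinates $(x,P)$ of $\mathfrak h$. Choose a set $\mathcal I$ of $\dim\mathcal Z\le9D/t$ rows whose minor has the largest absolute value, and let $\Pi_{\mathcal I}$ be the coordinate projection.

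By Cramer's rule, each coordinate of $u\in\mathcal Z$ is a combination of its $\mathcal I$-coordinates with coefficients in $[-1,1]$. Hence $|\Pi_{\mathcal I}u|\ge|u|/D$ on $\mathcal Z$. We claim that
$$S+\Pi_{\mathcal I}\succeq(4tD)^{-2}I. \tag{4}$$
Write a unit vector as $u=u'+u''$ with $u'\in\mathcal Z$ and $u''\perp\mathcal Z$. If $|u''|\ge1/(4D)$, then $\langle u,Su\rangle\ge(4tD)^{-2}$. Otherwise $|\Pi_{\mathcal I}u|\ge\frac1{2D}-\frac1{4D}=\frac1{4D}$. This proves (4).

Define
$$F_x(\theta)=\Big(\prod_{P:\,(x,P)\in\mathcal I}e^{i\theta_{x,P}P}\Big)\,g_{1,x}C(\theta^1)\,g_{2,x}C(\theta^2)\cdots g_{L,x}C(\theta^L). \tag{5}$$
The factors $C(\theta^i)$ do not depend on $x$, so they will need no controls.

**Lemma 8.** If $H_1,\dots,H_M\in\mathfrak g$ satisfy $\|H_x\|\le4K^{-10}$, there is a $\theta$ with $F_x(\theta)=e^{H_x}F_x(0)$ for all $x$.

*Proof.* Regard $M$-tuples as block-diagonal matrices. Moving the constant factors of (5) to the right gives
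$$\Phi(\theta):=F(\theta)F(0)^{-1}=\prod_{s=1}^pe^{\theta_sB_s},$$
where $B_s\in\mathfrak h$, $\|B_s\|=1$ and $p\le15\ell L+D\le16D$. The $B_s$ are the tuples $(c_{i,x}Ac_{i,x}^{-1})_x$, for the transported marks $A$, together with the basis vectors indexed by $\mathcal I$.

Put $J\theta=\sum_s\theta_sB_s$. By the definition of a tile and by (4),
$$JJ^*\succeq\frac MKS+\Pi_{\mathcal I}\succeq\frac{I}{16Kt^2D^2}.$$
Also $|Y|\le\sqrt M\|Y\|$ on $\mathfrak h$. So $J$ has a linear right inverse $J^+$ with
$$\|J^+Y\|_{\ell^1}\le\Lambda\|Y\|,\qquad\Lambda=16tD^{3/2}(KM)^{1/2}\le16K^{73/16}.$$

For $\|\theta\|_{\ell^1}$ below an absolute constant, expanding the exponentials gives
$$\|\log\Phi(\theta)-J\theta\|\le c\|\theta\|_{\ell^1}^2,$$
with $c$ absolute and $\log$ the principal matrix logarithm. Moreover $\log\Phi(\theta)\in\mathfrak h$, because the trace of each block is continuous in $\theta$, lies in $2\pi i\mathbb Z$, and vanishes at $\theta=0$.

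Let $\eta=4K^{-10}$. Then $\Lambda^2\eta=O(K^{-7/8})$. For large $K$, the continuous map
$$Y\mapsto H+Y-\log\Phi(J^+Y)$$
therefore sends the ball $\{Y\in\mathfrak h:\|Y\|\le2\eta\}$ into itself. At a Brouwer fixed point, $\Phi(J^+Y)=e^H$. ∎

## 4. Multiplexors near the identity

Use the $17\log t$ most significant qubits as a *flag*. Its value is a triple $(z,y,x)$, where $z$ has $\log t$ bits and each of $y,x$ takes $M$ values. Write $z=\mathbf 1$ when all bits of $z$ are 1.

**Lemma 9.** Let $W_{y,x}\in U(K)$ satisfy $\|W_{y,x}-I\|\le K^{-10}$. Let $\mathcal W$ apply $W_{y,x}$ to $R_1$ when the flag is $(\mathbf1,y,x)$, and act as the identity when $z\ne\mathbf1$. Then $\mathcal W$ is realized by a fixed arrangement of $O(M^2K^2/t)$ cheap operations and $ML$ copies of the tile, in $\lceil M/q\rceil L$ tile rounds.

*Proof.* Write $W_{y,x}=e^{i\phi_{y,x}}e^{H_{y,x}}$ with $H_{y,x}\in\mathfrak g$ and $\|H_{y,x}\|\le4K^{-10}$. For each $y$, Lemma 8 gives parameters $\theta_y$ such that
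$$W_{y,x}=e^{i\phi_{y,x}}F_x(\theta_y)F_x(0)^{-1}\quad\text{for all }x.$$

The phases cost $M^2$ cheap operations. The factor $F_x(0)^{-1}$ does not depend on $y$. We apply it once for each $x$, conditioned on $z=\mathbf1$ and on $x$, at a total cost of $O(MK^2)$ cheap operations.

It remains to realize, for each $y$, the operator $\mathcal W_y$ that applies $F_x(\theta_y)$ on the flags $(\mathbf1,y,x)$ and the identity on all other flags. Follow (5). Apply each tile without controls. Apply each Clifford factor and each rotation indexed by $\mathcal I$ conditioned on its flag $(\mathbf1,y,x)$.

On flags not beginning with $(\mathbf1,y)$, this applies the unwanted unitary $F_*=C(\theta_y^1)\cdots C(\theta_y^L)$. Remove it by applying $F_*^{-1}$ unconditionally, and then $F_*$ conditioned on $(\mathbf1,y)$. Thus $\mathcal W_y$ uses $L$ tiles and
$$LM+9D/t+O(K^2)=O(MK^2/t)$$
cheap operations. Here we used $\nu\ge t^9=Mt$.

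Finally, treat up to $q$ values of $y$ at once, assigning them distinct registers among $R_1,\dots,R_q$. Conditioned on the value of $y$, swap $R_1$ with the assigned register. Run the circuit for each $\mathcal W_y$ on its own register, and swap back. Operations belonging to different $y$ are block diagonal in the flag and act on different registers, so they commute. We can therefore interleave them so that their tiles run simultaneously. ∎

Since $L\le MK^2/\nu$ and $h\le\nu$, the operator $\mathcal W$ has cost at most
$$M^2K^2\big(\alpha+n^{O(1)}/t\big), \tag{6}$$
where $\alpha=\ell/\nu$ for size and $\alpha=h/(q\nu)$ for depth.

## 5. From a neighbourhood of the identity to every target

Divide the basis $e_0,\dots,e_{N-1}$ into *pages* of $K^2$ consecutive vectors. A page is specified by the top $n-2k$ qubits, which include the flag. We view the restriction of a vector to a page as a $K\times K$ matrix $X$ with rows indexed by $R_1$. A unitary $W$ on $R_1$ then acts by $X\mapsto WX$.

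Swapping two pages is cheap. So is *mixing* two pages by a scalar $2\times2$ unitary.

The *scratch space* is the span of the last $N/t$ basis vectors, namely those with $z=\mathbf1$. Fix one page with each flag $(\mathbf1,y,x)$. A *batch* swaps $M^2$ distinct pages outside the scratch space with these pages, applies an operator $\mathcal W$ from Lemma 9, and swaps back.

A batch multiplies each chosen page by its own near-identity unitary. It fixes all other pages outside the scratch space, and maps the scratch space to itself. Its cost is (6), and its inverse is also a batch.

The next lemma eliminates the $2K^2$ real coordinates of a page using two unitaries with $K^2$ parameters each. It is a quantitative variant of the block-ZXZ factorization [19].

**Lemma 10.** Suppose two pages hold $(Y,AY)$ with $\|A\|\le\frac14$. They can be brought to the form $(Y',0)$ by four mixings and two multiplications of the second page by unitaries $W_1,W_2$. These satisfy $\|W_i-I\|\le c\|A\|$, with $c$ absolute.

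*Proof.* The Hadamard mixing gives a pair $(Y_1,CY_1)$, where $C=(I-A)(I+A)^{-1}$. Take the polar decomposition $C=W_1^*Q$. Both factors are $I+O(\|A\|)$.

Apply $W_1$ to the second page and mix by the Hadamard matrix again. The result is $(Y_2,A'Y_2)$, where $A'=(I-Q)(I+Q)^{-1}$ is Hermitian and has norm $O(\|A\|)$.

Next mix by $\frac1{\sqrt2}\begin{pmatrix}1&i\\1&-i\end{pmatrix}$. This gives $(Y_3,C'Y_3)$, where $C'=(I-iA')(I+iA')^{-1}$ is unitary. Applying $W_2=C'^*$ makes the two pages equal, and a last Hadamard mixing clears the second. ∎

**Lemma 11.** Let $0\le j<N$, and let $v$ be a unit vector orthogonal to $e_0,\dots,e_{j-1}$. There is a unitary that fixes $e_0,\dots,e_{j-1}$ and sends $v$ to $e_j$, and that consists of at most $2(N-j)/(M^2K^2)$ batches and $O(N/t)$ cheap operations. The order in which batches and cheap operations occur does not depend on $v$.

*Proof.* Call a page *free* if it lies outside the scratch space and contains none of $e_0,\dots,e_{j-1}$. Form $M^2$ groups of $s$ free pages each, leaving fewer than $M^2$ free pages unused. Then $sM^2K^2\le N-j$. If $s>0$, the vectors $e_0,\dots,e_{j-1}$ lie outside the scratch space, so batches on free pages fix them.

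*Pivoting.* Order the matrices $X_1,\dots,X_s$ in each group so that
$$X_r^*X_r\preceq\frac Kr\sum_{i\le r}X_i^*X_i\qquad(1\le r\le s). \tag{7}$$
To do this, choose them from last to first. Suppose $r$ matrices remain, and let $\Gamma=\sum X_i^*X_i$ over these, with pseudoinverse $\Gamma^+$. Then $\sum_i\operatorname{tr}(X_i\Gamma^+X_i^*)=\operatorname{rank}\Gamma\le K$, so some term is at most $K/r$. That matrix satisfies $X_i^*X_i\preceq(K/r)\Gamma$, because $\ker\Gamma\subset\ker X_i$.

*Elimination.* For $r=2,\dots,s$, merge page $r$ of each group into its first page. Each merge multiplies the stacked pair of pages on the left by a $2K\times2K$ unitary. So before step $r$, the first page holds a matrix $Y$ with $Y^*Y=\sum_{i<r}X_i^*X_i$.

For $r\le K^{22}$, use a QR factorization, at a cost of $O(K^2)$ cheap operations per merge. The total is $O(M^2K^{24})=O(K^{25})=O(N/K)$.

For $r>K^{22}$, (7) gives $X_r^*X_r\preceq\frac K{r-K}Y^*Y$. Hence $X_r=AY$ with $A=X_rY^+$ and $\|A\|^2\le2K^{-21}$. For large $K$, the unitaries of Lemma 10 are then within $K^{-10}$ of $I$. So step $r$, performed in all groups at once, takes two batches and $4M^2$ mixings. There are $O(N/K^2)$ mixings in total.

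*Clean-up.* The vector is now supported on the $M^2$ first pages, the unused free pages, at most one further page, and the scratch space. These contain $O(K^3+N/t)=O(N/t)$ coordinates, and the coordinates with index below $j$ are still zero. Send the vector to $e_j$ by two-level unitaries on pairs $(e_j,e_i)$ with $i>j$, followed by a phase on $e_j$. Pad with identity operations so that the number of steps is independent of $v$. ∎

*Proof of Proposition 5.* Apply Lemma 11 successively to the columns $j=0,\dots,m-1$ of the target. This sends them to $e_0,\dots,e_{m-1}$. The inverse product has the target as its first $m$ columns. It consists of batches and cheap operations in an order independent of the target.

By (6), its cost is at most
$$\big(\alpha+n^{O(1)}/t\big)\sum_{j<m}2(N-j)+Nm\,n^{O(1)}/t.$$
The sum equals $d+m$. Since $d\ge Nm$, $\alpha\le1$ and $t\le N$, the cost is at most $d(\alpha+n^{O(1)}/t)$. ∎

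## 6. Construction of tiles

At a Clifford circuit, the rank of the differential can be found by counting distinct transported Pauli strings, as in [15]. For CNOT circuits there is a simple way to do this.

Transported back to the input, the operators $Z_i$ and $X_i$ have the form $Z^{u_i}$ and $X^{v_i}$, with nonzero $u_i,v_i\in\mathbb F_2^k$. Initially $u_i=v_i=\mathbf e_i$. A CNOT with control $a$ and target $b$ performs
$$u_b\leftarrow u_b+u_a,\qquad v_a\leftarrow v_a+v_b.$$
Call the gate *fresh* if the new $u_b$ differs from every earlier value of every $u_i$, and the new $v_a$ differs from every earlier value of every $v_i$.

**Lemma 12.** Mark $Z_b,Y_b,X_a,Y_a$ immediately after each of $f$ fresh gates. Then the frame operator is a projection of rank $4f$.

*Proof.* Write a Pauli string, up to sign, as ($X$-part $|$ $Z$-part). The four marks transport to
$$(0\,|\,u_b),\quad(v_b\,|\,u_b),\quad(v_a\,|\,0),\quad(v_a\,|\,u_a).$$
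These are distinct, since the $u_i$ form a basis and so do the $v_i$. Each has a part that occurs in no earlier mark. ∎

### 6.1 Proof of Theorem 1

Let $w=\lfloor n/52\rfloor$ and $k=2w$. Label the qubits $a_i,b_i$ for $i\in\mathbb Z/w$. Let $\gamma$ run through a Gray code on $\mathbb F_2^{\mathbb Z/w}$, starting at $0$. Whenever bit $s$ of $\gamma$ flips, apply the $w$ gates $\mathrm{CNOT}(a_i\to b_{i+s})$.

The vectors $u_{a_i}$ and $v_{b_j}$ never change. After each layer,
$$u_{b_j}=\mathbf e_{b_j}+\sum_i\gamma_{j-i}\mathbf e_{a_i},\qquad v_{a_i}=\mathbf e_{a_i}+\sum_j\gamma_{j-i}\mathbf e_{b_j}.$$
Each of these vectors determines both its qubit and $\gamma$. Since $\gamma$ never repeats, every gate is fresh. We obtain a tile with $\ell=w(2^w-1)$ and $\nu=4\ell\ge K^{1/2}$.

Apply Proposition 5 with $q=1$ and with $t$ the largest power of two not exceeding $K^{1/18}$. Then $1/t=O(2^{-n/468})$, so $n^{O(1)}/t=O(2^{-n/500})$. ∎

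### 6.2 Proof of Theorems 2 and 3

Set
$$t=2^{\lceil\log^2n\rceil},\qquad q=26,\qquad k=2\Big\lfloor\frac{n-17\log t}{52}\Big\rfloor,\qquad T=4\lceil\sqrt k\rceil.$$

**Step 1: short segments.** In each case we construct a marked $k$-qubit circuit of depth $T$, called a *segment*, with
$$\mathcal F\succeq\sigma\Pi_{\mathcal V_0},\qquad\nu_0:=\dim\mathcal V_0=\kappa kT/2-O(k), \tag{8}$$
where $\sigma>0$ depends only on the model.

*(a) A fixed gate $G$.* Let the layers be independent uniformly random perfect matchings. At each gate $e$, mark the six one-qubit Paulis before it and the six after it.

Transported to just before $e$, these marks span $\mathfrak l+G^{-1}\mathfrak lG$ on its pair of qubits. Their frame operator therefore dominates $2\sigma\Pi_e$ for some $\sigma=\sigma(G)>0$, where $\Pi_e$ projects onto the orthogonal complement of $\mathfrak l$ in that span. The range of $\Pi_e$ has dimension $\kappa$. It lies in the span of the nine weight-two Paulis on the pair.

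These nine-dimensional spaces are orthogonal for distinct pairs. So, after transport to a common time, $\Pi_e\Pi_f=0$ for distinct gates in the same layer. If $f$ is in a later layer than $e$, its pair is uniform given all earlier layers (list the gates in each layer in random order). Hence
$$\mathbb E\operatorname{tr}(\Pi_e\Pi_f)\le\kappa\Big/\binom k2.$$

Choose an orthonormal basis of each range, and let $\Gamma$ be the Gram matrix of all $\kappa kT/2$ vectors. For some choice of matchings,
$$\|\Gamma-I\|_F^2=\sum_{e\ne f}\operatorname{tr}(\Pi_e\Pi_f)=O(T^2)=O(k).$$
Then all but $O(k)$ eigenvalues of $\Gamma$ are at least $\frac12$. The nonzero eigenvalues of $\Gamma$ and of $\sum_e\Pi_e$ agree, which gives (8).

*(b) The unrestricted brick wall.* Take every gate to be SWAP. Call a gate on $(i,i+1)$ *interior* if $T<i<k-T$. There are $kT/2-O(k)$ interior gates. Mark the nine weight-two Paulis before each of them.

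For a gate in layer $s$, these marks transport back to the nine weight-two Paulis on the input qubits $i-s+1$ and $i+s$. This pair determines $(i,s)$. So the transported marks are orthonormal, and (8) holds.

*(c) The CNOT brick wall.* Orient every gate as $i\to i+1$. The largest index in the support of $u_j$ is always $j$, and the smallest index in the support of $v_j$ is always $j$.

Consider the gate $(i,i+1)$ in layer $s$. Induction on $s$, using the update rules, shows that immediately after this gate:

- the smallest index in the support of $u_{i+1}$ is $i+1-s$, provided $s\le i$;
- the largest index in the support of $v_i$ is $i+s$, provided $i+s\le k$.

So every interior gate is fresh. Marking the interior gates as in Lemma 12 gives (8).

**Step 2: a long tile.** Put $w=\lceil\log(t^9\nu_0)\rceil+2=O(\log^2n)$. Divide the $k$ qubits into intervals with lengths between $w$ and $2w$. Concatenate $t^9$ copies of the segment.

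Between consecutive copies insert an independent *scrambler* $g$, which is a tensor product of independent uniformly random Clifford unitaries on the intervals. A scrambler has depth $O(w^3)$, even with nearest-neighbour gates.

Let $A=\sum_Pa_P\,iP$ and $B=\sum_Qb_Q\,iQ$ be fixed unit vectors in $\mathfrak g$. The law of $g$ is unchanged by multiplication on either side by a Pauli string. Averaging over these multiplications removes all cross terms, so
$$\mathbb E\langle A,gBg^{-1}\rangle^2=\sum_{P,Q}a_P^2b_Q^2\Pr(gQg^{-1}=\pm P)\le\frac1{4^w-1}.$$
The last step holds because $Q$ is nontrivial on some interval, where its image is uniform among the non-identity strings.

Take an orthonormal basis of $\mathcal V_0$ in each copy, and let $\Gamma$ be the Gram matrix of all $t^9\nu_0$ transported vectors. For two vectors from different copies, condition on every scrambler except one lying between them, and use the estimate above. This gives
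$$\mathbb E\|\Gamma-I\|_F^2\le\frac{(t^9\nu_0)^2}{4^w-1}<\frac14 .$$
Hence $\Gamma\succeq\frac12I$ for some choice of scramblers. Since $\sigma/2\ge1/K$ for large $n$, we have a tile with
$$\nu=t^9\nu_0,\qquad h=t^9\big(T+O(\log^6n)\big).$$
Also $\ell\le hk/2\le\nu$, because $\kappa\ge3$.

**Step 3: the count.** The hypotheses of Proposition 5 hold for large $n$. Since $qk=n-O(\log^2n)$,
$$\frac h{q\nu}=\frac2{\kappa n}\Big(1+O\Big(\frac{\log^6n}{\sqrt n}\Big)\Big).$$
The term $n^{O(1)}/t$ is smaller than every negative power of $n$. This proves the depth bound in Theorem 2. The size bound follows because size is at most $n/2$ times depth.

**Step 4: fitting into one brick wall.** In the unrestricted model, fill unused positions with identity gates, and give each piece even depth.

For CZ, Section 2.2 realizes the cheap operations in the brick wall. By (∗), the scramblers on all registers can run simultaneously in depth $O(w^3)$. It remains to run segments of type (c) on the active registers, with the identity elsewhere, in exactly $T$ layers of the full wall. Since $k$ is even, the layers inside each register align with those of the wall.

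Write each CNOT as CZ conjugated by a Hadamard gate on its target. The first qubit of a segment is only ever a control. The last is only ever a target, so its Hadamard gates cancel except at the beginning and the end. Neither qubit carries a mark.

Thus, between the first and last of these $T$ layers, no one-qubit gate acts on an end qubit of an active register or on a qubit outside the active registers. Every unwanted CZ of the full wall joins two such qubits, so it commutes with all gates in this period. It occurs $T/2$ times, which is an even number, and therefore cancels. This proves Theorem 3. ∎

## 7. Proof of Corollary 4

Let the wall have $2s$ layers, so that $r=(n-1)s$. The upper bound on $\mathcal C(U)$ follows from $\mathcal C(U)\le r$ and Theorem 2.

For the lower bound, let $\rho(s)$ be the maximal rank of the differential of the product map $U(4)^r\to U(N)$, with $\rho(0)=0$. The product rule and (2) give
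$$\rho(s+s')\le\rho(s)+\rho(s'),\qquad\rho(s)\le9(n-1)s+3n+1.$$
By Theorem 3 and Sard's theorem, there is an $s_*$ with $9(n-1)s_*=(1+O(n^{-1/3}))4^n$ such that $\rho(s)=4^n$ for all $s\ge s_*$.

For $1\le s\le s_*$, write $s_*=as+b$ with $0\le b<s$. Then $as\ge s_*/2$, and
$$a\rho(s)\ge4^n-9(n-1)b-3n-1\ge9(n-1)as\,\big(1-O(n^{-1/3})\big).$$
So for every $s$,
$$\rho(s)\ge\big(1-O(n^{-1/3})\big)\min\{9r,4^n\}.$$

We finish with the dimension argument of [15]. By (2), the unitaries of complexity at most $r'$ form a semialgebraic set of dimension at most $9r'+3n+1$. Suppose the preimage of this set in $U(4)^r$ has positive measure. Being semialgebraic, the preimage contains an open set. By analyticity, that open set contains a point where the rank is $\rho(s)$. Hence $9r'+3n+1\ge\rho(s)$.

Therefore $\mathcal C(U)\ge(\rho(s)-3n-1)/9$ almost surely, which completes the proof. ∎
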